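\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\setlist{itemsep=0.1em, topsep=0.2em, parsep=0.1em}

\title{On resilience of connectivity in regular graphs:\\
the internal partition conjecture is false}
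\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We disprove the internal partition conjecture, which goes back to a question
  of DeVos. A partition of the vertices of a graph into two non-empty parts is
  internal if every vertex has at least half of its neighbours in its own part.
  A graph has no such partition precisely when it is $(1/2)$-resilient with
  respect to connectivity, that is, when it cannot be disconnected by deleting
  at most half of the edges at each vertex. The conjecture asserts that for
  every $d$ only finitely many $d$-regular graphs have this property. We show
  that there is an absolute constant $C$ such that for all $d \geq C$ and $n
  \geq Cd$ with $dn$ even, some $d$-regular graph on $n$ vertices has no
  internal partition. The resilience of these graphs is the best possible: by a
  theorem of Stiebitz, one more deletion per vertex suffices to disconnect any
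  regular graph.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The study of vertex partitions under degree constraints goes back to the work of
Lov\'asz~\cite{lovasz} and Thomassen~\cite{thomassen}. One of its basic
questions is whether a graph can be cut in two so that no vertex loses many of
its neighbours. The same question is central to the theory of {\em local
resilience}, initiated by Sudakov and Vu~\cite{sudakovvu}. There an adversary
tries to destroy a property of a graph by deleting edges, subject to a budget at
each vertex.

\begin{definition}[$\alpha$-resilience]
  Let $\cP$ be a monotone increasing graph property and let $\alpha \in [0,1]$.
  A graph $G$ is {\em $\alpha$-resilient} with respect to $\cP$ if $G - H \in
  \cP$ whenever $H \subseteq G$ contains at most $\alpha \deg_G(v)$ edges at
  each vertex $v$.
\end{definition}

For connectivity the critical value of $\alpha$ is $1/2$. Complete graphs are
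$(1/2)$-resilient, and much sparser random graphs come close. Lee and
Sudakov~\cite{leesudakov} proved that for $p \gg \log n/n$ the random graph
$G_{n,p}$ is typically $(1/2 - o(1))$-resilient even with respect to
Hamiltonicity. Hitting time versions are due to Montgomery~\cite{montgomery} and
to Nenadov, Steger, and Truji\'c~\cite{nst}. Haller and
Truji\'c~\cite{hallertrujic} showed that once the random graph process has $(1/6
+ o(1)) n \log n$ edges, its giant component is typically $(1/2 -
\eps)$-resilient, but not $(1/2 + \eps)$-resilient, with respect to
connectivity. These results leave open what happens at $1/2$ itself. Can a
sparse graph be exactly as hard to disconnect as a complete graph?

A star can, for the trivial reason that none of its edges may be deleted. For
regular graphs the question is a well-known open problem, usually phrased in
terms of the cut which the adversary has to find.

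\begin{definition}[internal partition]
  A partition of $V(G)$ into two non-empty parts is {\em internal} if every
  vertex $v$ has at least $\deg_G(v)/2$ neighbours in its own part.
\end{definition}

Such partitions are also called {\em friendly} or {\em satisfactory}. We refer
to~\cite{btv} for a survey and to~\cite{morris} for their role in coordination
games. A graph is $(1/2)$-resilient with respect to connectivity if and only if
it has no internal partition. Indeed, the adversary may delete all edges across
an internal partition. Conversely, if the adversary succeeds, then a component
of the remaining graph and its complement form an internal partition.

The following was posed as a question by DeVos~\cite{devos} and appears as a
conjecture in the paper of Ban and Linial~\cite{banlinial}.

\begin{conjecture}[internal partition conjecture]\label{conj:devos}
  For every $d$, all but finitely many $d$-regular graphs have an internal
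  partition.
\end{conjecture}

There is considerable evidence in its favour. Shafique and
Dutton~\cite{shafiquedutton} proved it for $d \in \{3,4\}$, and Ban and
Linial~\cite{banlinial} for $d = 6$; see~\cite{bnp} for partial results when $d
= 5$. A theorem of Stiebitz~\cite{stiebitz} provides, in every regular graph, a
partition which misses the requirement by at most one neighbour per vertex. The
loss can be avoided in triangle-free graphs of even degree
(Kaneko~\cite{kaneko}), in graphs of girth at least five (Diwan~\cite{diwan}),
and more generally in $C_4$-free graphs (Ma and Yang~\cite{mayang}), provided $d
\geq 3$. Linial and Louis~\cite{liniallouis} showed that almost all regular
graphs of a given even degree have an internal partition. Related results on
bisections of binomial random graphs were obtained in~\cite{ackk, fknss, mss}.
In the other direction, Ban and Linial~\cite{banlinial} found several families
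of regular graphs without an internal partition, all of them dense.

\subsection{Our results}

Our main result is that Conjecture~\ref{conj:devos} fails for every large
degree, and that counterexamples exist of every feasible order beyond a constant
multiple of the degree.

\begin{theorem}\label{thm:main}
  There is a constant $C$ such that for all integers $d \geq C$ and $n \geq Cd$
  with $dn$ even, there is a $d$-regular graph on $n$ vertices which has no
  internal partition. Equivalently, this graph is $(1/2)$-resilient with respect
  to connectivity.
\end{theorem}

All graphs in this paper are simple. Note that $d$ may be fixed while $n$ tends
to infinity, and that $d$ may be even, in which case a vertex is allowed to have
exactly half of its neighbours in the other part.

The theorem determines exactly how resilient a regular graph can be. Following
Sudakov and Vu, let $\rho(G)$ be the smallest maximum degree of a subgraph $H
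\subseteq G$ for which $G - H$ is disconnected.

\begin{theorem}\label{thm:extremal}
  Let $d$ and $n$ be as in Theorem~\ref{thm:main}. The maximum of $\rho(G)$ over
  all $d$-regular graphs $G$ on $n$ vertices is $\floor{d/2} + 1$.
\end{theorem}

The upper bound follows from Stiebitz's theorem, see
Proposition~\ref{prop:optimal}.

A further consequence concerns {\em asynchronous majority dynamics}. Every
vertex holds one of two opinions, and in each step one vertex which disagrees
with more than half of its neighbours changes its opinion. Each step decreases
the number of edges whose ends disagree. Hence the process stops, either in
unanimity or at an internal partition.

\begin{corollary}
  For every sufficiently large $d$ there are arbitrarily large $d$-regular
  graphs on which asynchronous majority dynamics ends in unanimity for all
  initial opinions and every order of updates.
\end{corollary}

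The constant $C$ given by the proof is very large, and we make no attempt to
optimise it. In particular, the argument says nothing about $d = 5$, and it
would be interesting to find the smallest degree for which the conjecture fails.

\section{Preliminaries}\label{sec:preliminaries}

For a vertex $v$ of a graph we write $N(v)$ for its neighbourhood and $N[v] :=
N(v) \cup \{v\}$. For sets of vertices $S$ and $T$, not necessarily disjoint, we
put $e(S,T) := \sum_{v \in S} |N(v) \cap T|$. Logarithms are natural, and all
constants implicit in the $O$-notation are absolute.

We use Hoeffding's inequality for sampling without replacement~\cite{hoeffding}
and, only for the upper bound in Theorem~\ref{thm:extremal}, the theorem of
Stiebitz~\cite{stiebitz}.

\begin{lemma}[Hoeffding's inequality]\label{lem:hoeffding}
  Let $Z$ be the sum of $M \geq 1$ entries sampled uniformly without replacement
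  from a list of numbers in $[0,2]$. Then $\Pr[|Z - \mathbb{E} Z| \geq t] \leq 2
  \exp(-t^2/(2M))$ for all $t > 0$.
\end{lemma}

\begin{theorem}[Stiebitz]\label{thm:stiebitz}
  Let $s,t \geq 1$ be integers. The vertex set of every graph of minimum degree
  at least $s + t + 1$ can be partitioned into two non-empty sets which induce
  subgraphs of minimum degree at least $s$ and at least $t$, respectively.
\end{theorem}

Our graphs are assembled from random-like pieces with almost equal degrees. The
next lemma supplies them. It is of a standard kind, and its last part uses the
switching method (see McKay~\cite{mckay}).

\begin{lemma}\label{lem:pieces}
  Let $d$ be a sufficiently large integer. Let $X$ and $Y$ be non-empty sets
  which are either disjoint or equal, with $N := |X \cup Y| \geq d/4$. Suppose
  that some graph with $M$ edges, each joining a vertex of $X$ to a vertex of
  $Y$, has average degree $D \leq d$ on $X$ and average degree at most $d$ on
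  $Y$. Then there is such a graph with the following additional properties:
  \begin{enumerate}[(i)]
    \item\label{piece-deg} degrees within $X$ differ by at most one, and so do
      degrees within $Y$;
    \item\label{piece-disc} $\big| e(S,T) - D|S||T|/|Y| \big| \leq d^{2/3} N$
      for all $S \subseteq X$ and $T \subseteq Y$;
    \item\label{piece-small} if $N \geq 1000 d$ and $M \geq dN/10$, then every
      set of $s \leq 10^{-8} N$ vertices spans at most $ds/20$ edges.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We may assume $M \geq 1$. Choose $M$ of the available pairs uniformly at
  random. There are at most $\binom{2dN + N}{N} \leq (9d)^N$ possible degree
  sequences. Among the most likely ones, let $\mathbf d$ minimise the sum of
  squares.

  We claim that $\mathbf d$ satisfies~\ref{piece-deg}. Otherwise there are $u,v$
  on the same side with $\mathbf d(u) \geq \mathbf d(v) + 2$. Fix a graph with
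  degree sequence $\mathbf d$, except for the way in which the $r$ other
  vertices adjacent to exactly one of $u,v$ are distributed between the two. If
  $i$ of them go to $u$, then $2i - r \geq 2$ and so $\binom{r}{i} \leq
  \binom{r}{i-1}$. Moving one unit of degree from $u$ to $v$ thus gives a
  sequence which is at least as likely and has a smaller sum of squares, a
  contradiction.

  Let $\Gamma$ be the random graph conditioned on having degree sequence
  $\mathbf d$. Its maximum degree is at most $d$. Before conditioning, the
  expectation of $e(S,T)$ is within $2d \leq d^{2/3}N/2$ of $D|S||T|/|Y|$. By
  Lemma~\ref{lem:hoeffding} with $t = d^{2/3}N/2$, and since $M \leq dN$, the
  probability that $\Gamma$ violates~\ref{piece-disc} is at most
  \[
    (9d)^N \cdot 4^N \cdot 2\exp(-d^{1/3}N/8) < 1/2.
  \]

  Now assume that $N \geq 1000d$ and $M \geq dN/10$. Let $F$ be a set of at most
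  $M/2$ pairs, let $uv \notin F$, and consider an outcome of $\Gamma$ which
  contains $F$ and $uv$. At least $M/2 - 2d^2 \geq M/4$ of its edges $xy \notin
  F$ have no end in $N[u] \cup N[v]$. Name the ends so that $x$ is on the side
  of $u$. Replacing $uv$ and $xy$ by $uy$ and $xv$ gives another outcome
  containing $F$, and each outcome arises in at most $d^2$ ways. Hence
  \[
    \Pr[uv \in \Gamma \mid F \subseteq \Gamma] \leq 4d^2/M \leq 40d/N.
  \]
  Let $1 \leq s \leq 10^{-8}N$ and $j := \ceil{ds/20} \leq M/2$. The probability
  that some $s$ vertices span at least $j$ edges is at most
  \[
    \binom{N}{s} \Big( \frac{e s^2}{2j} \cdot \frac{40 d}{N} \Big)^j
    \leq \Big( \frac{eN}{s} \Big)^s \Big( \frac{s}{N} \Big)^{ds/40}
    \leq 10^{-s}.
  \]
  These bounds sum to less than $1/2$, which proves the lemma.
\end{proof}

The arrangement of the pieces is described by a weighted graph. A {\em network}
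is a finite set of {\em nodes} with symmetric weights $w(u,v) \geq 0$, where
loops $w(v,v) > 0$ are allowed. Some nodes are designated as {\em tips} and the
others are {\em ordinary}. Two nodes are {\em neighbours} if the weight between
them is positive, and unspecified weights are zero. A {\em state} assigns a
value $x(v) \in [-1,1]$ to every node. The {\em weight} of $v$ and the {\em
field} at $v$ are
\[
  W(v) := \sum_u w(v,u) \qquad \text{and} \qquad h(v) := \sum_u w(v,u) x(u).
\]

\begin{definition}\label{def:stable}
  Given a state $x$ and $\delta > 0$, an ordinary node $v$ is {\em
  $\delta$-stable} if
  \[
    x(v) < 1 \implies h(v) \leq \delta W(v) \qquad \text{and} \qquad
    x(v) > -1 \implies h(v) \geq -\delta W(v).
  \]
  A tip $t$ is {\em $\delta$-stable} if $x(t) \in \{-1,1\}$ and $x(t)h(t) \geq
  -W(t)/20$.
\end{definition}

The condition for tips does not depend on $\delta$. Both conditions are
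preserved when $x$ is replaced by $-x$. When a state is fixed, we often use the
name of a node for its value.

\section{The proof}\label{sec:proof}

We start with an outline. The graph is obtained from a network by replacing each
node $v$ with a set of about $W(v)d$ vertices. Ordinary nodes are joined by the
graphs of Lemma~\ref{lem:pieces}. A tip becomes a clique whose vertices have the
same closed neighbourhood, and such a clique cannot be split by an internal
partition. If we label the two parts of an internal partition by $\pm 1$ and
average over each set, we essentially obtain a state in which all nodes are
stable.

We therefore need a network whose stable states are unanimous. The all-zero
state is stable at every ordinary node, so only the tips can exclude it. However,
a tip has fewer than $d$ vertices, and the averaging is accurate only if
neighbouring sets have comparable sizes. The influence of the tips must thus be
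carried through an unbounded number of scales.

Our network is a {\em comb}. Its spine is a sequence of levels of geometrically
decreasing weight which ends in a tip. Each level has two nodes, whose values
are either unanimous or nearly opposite. From each level hangs a {\em ladder},
which ends in a tip of its own. If the level has values close to $(1,-1)$, then
the ladder amplifies the influence of its tip enough to make the level unstable.
In the remaining non-unanimous case both values lie strictly between $-1$ and
$1$. Then both fields almost vanish, and the two resulting equations show that
the next level is not unanimous either. A lack of unanimity at the top is thus
passed down the spine to its tip, which is a contradiction.

Throughout this section we fix
\[
  \kappa := 10^{-2}, \quad \mu := 10^{-4}, \quad \beta := 10^{-7}, \quad
  \delta := 10^{-20}, \quad \eta := 10^{-35}, \quad
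  \gamma := \frac{\kappa}{2\kappa - 2\mu}.
\]
Note that $0.505 < \gamma < 0.506$.

\subsection{Ladders and combs}

\begin{definition}[ladder]
  Let $k \geq 2$, $\omega_1 > 0$, and $\beta_1, \dots, \beta_k \in [\beta^2,
  \beta]$, and put $\omega_{i+1} := \beta_i \omega_i$. The {\em ladder} with
  {\em base} $(p_0,q_0)$ and {\em scale} $\omega_1$ has, besides its base,
  ordinary nodes $p_1,q_1, \dots, p_k,q_k$ and a tip $t$. Its weights are
  \[
    w(p_{i-1},p_i) = w(q_{i-1},q_i) = (1 + \beta_i)\omega_i, \qquad
    w(p_{i-1},q_i) = w(q_{i-1},p_i) = \omega_i
  \]
  for $1 \leq i \leq k$, and $w(p_k,t) = w(q_k,t) = 2\omega_{k+1}$.
\end{definition}

Given a state, write $s_i := p_i + q_i$ for $0 \leq i \leq k$, and $s_{k+1} :=
2t$.

\begin{lemma}\label{lem:ladder}
  Suppose that all nodes of a ladder outside its base are $\delta$-stable, that
  $t = 1$, and that $\max\{p_0,q_0\} \geq 3/4$. Then $s_0, s_1 \geq -4\beta$.
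  Moreover, if $s_0 \geq 0$ then $s_1 = 2$.
\end{lemma}
\begin{proof}
  For $1 \leq i \leq k$ we have $W(p_i) \leq 3\omega_i$ and
  \[
    h(p_i)/\omega_i = s_{i-1} + \beta_i (p_{i-1} + s_{i+1}) +
    \beta_i\beta_{i+1} p_{i+1},
  \]
  where the last term is absent if $i = k$. As $3\delta + \beta_i\beta \leq
  \beta_i/10$, stability gives
  \begin{align}
    p_i < 1 &\implies s_{i-1} + \beta_i(p_{i-1} + s_{i+1}) \leq \beta_i/10,
    \label{eq:lad-up} \\
    p_i > -1 &\implies s_{i-1} + \beta_i(p_{i-1} + s_{i+1}) \geq -\beta_i/10.
    \label{eq:lad-low}
  \end{align}
  The same holds with $q$ in place of $p$.

  Stability of the tip gives $s_k \geq -1/10$. If $1 \leq i \leq k$ and $s_i >
  -2$, then~\eqref{eq:lad-low} applies to $p_i$ or to $q_i$ and yields $s_{i-1}
  \geq -4\beta$. By downward induction,
  \begin{equation}\label{eq:lad-sums}
    s_k \geq -1/10 \qquad \text{and} \qquad s_i \geq -4\beta \quad \text{for }
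    0 \leq i < k.
  \end{equation}
  This proves the first assertion.

  By symmetry assume $p_0 \geq 3/4$. We claim that $p_i \geq 3/4$ for all $i
  \leq k$. Otherwise take the first $i$ with $p_i < 3/4$. Then $q_i > -1$
  by~\eqref{eq:lad-sums}. Subtracting~\eqref{eq:lad-low} for $q_i$
  from~\eqref{eq:lad-up} for $p_i$ gives $p_{i-1} - q_{i-1} \leq 1/5$. Hence
  $s_{i-1} \geq 13/10$, which contradicts~\eqref{eq:lad-up}.

  Finally, we show for $i = k+1, k, \dots, 1$ that
  \begin{equation}\label{eq:lad-alt}
    s_i = 2 \quad \text{or} \quad s_{i-1} < 0.
  \end{equation}
  This is true for $i = k+1$. Suppose that it holds for $i+1$ and that $s_i <
  2$. If $s_{i+1} = 2$, apply~\eqref{eq:lad-up} to one of $p_i,q_i$ which is
  smaller than $1$ to get $s_{i-1} \leq \beta_i(1/10 + 1 - 2) < 0$. Otherwise
  $s_i < 0$, and so $p_i < 1$. Since $p_{i-1} \geq 3/4$ and $s_{i+1} \geq
  -1/10$, we obtain from~\eqref{eq:lad-up} that $s_{i-1} \leq \beta_i(1/10 - 3/4
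  + 1/10) < 0$. This proves~\eqref{eq:lad-alt}, and the case $i = 1$ is the
  second assertion.
\end{proof}

\begin{definition}[comb]
  Let $L \geq 1$ and $\sigma > 0$, and put $\sigma_j := \kappa^j\sigma$. A {\em
  comb} has a tip $t^*$ and, for $0 \leq j \leq L$, two ordinary nodes $a_j,b_j$
  which form its $j$-th {\em level}. The weights within level $0$ are
  \[
    w(a_0,a_0) = \gamma\sigma, \qquad w(a_0,b_0) = (\gamma + 2\kappa -
    \mu)\sigma, \qquad w(b_0,b_0) = (\gamma + 2\kappa)\sigma.
  \]
  For $1 \leq j \leq L$ we set
  \[
    w(a_{j-1},a_j) = w(a_{j-1},b_j) = \sigma_j, \qquad
    w(a_j,b_j) = (2\kappa - \mu)\sigma_j, \qquad w(b_j,b_j) = 2\kappa\sigma_j,
  \]
  and we set $w(a_L,t^*) = 2\kappa\sigma_L$. In addition, for each $0 \leq j
  \leq L$ the comb contains a ladder with base $(a_j,b_j)$ and scale
  $\mu\sigma_j$, all of whose other nodes are new. We call it {\em ladder $j$}.
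\end{definition}

Given a state of a comb, define
\[
  z_j := a_j + b_j \quad (0 \leq j \leq L), \qquad z_{L+1} := 2t^*, \qquad
  y_0 := \gamma z_0, \qquad y_j := a_{j-1} \quad (1 \leq j \leq L+1).
\]
The property which is passed down the spine is
\begin{equation}\label{eq:invariant}
  |z_j| < 2 \qquad \text{and} \qquad |y_j - \gamma z_j| \leq \mu/10.
  \tag{$\star$}
\end{equation}

\begin{lemma}\label{lem:step}
  Let $0 \leq j \leq L$. Suppose that all nodes of level $j$, of ladder $j$, and
  of level $j+1$ are $\delta$-stable, where level $L+1$ is understood to be
  $\{t^*\}$. If~\eqref{eq:invariant} holds for $j$, then $|a_j|, |b_j| < 1$
  and~\eqref{eq:invariant} holds for $j+1$.
\end{lemma}
\begin{proof}
  Write $a,b,y,z$ for $a_j,b_j,y_j,z_j$. Let $z' := z_{j+1}$, and let $s := p_1
  + q_1$ be the sum of the values in the first pair of ladder $j$. Put
  \begin{equation}\label{eq:AB}
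    A := y + (2\kappa - \mu) b + \kappa z' + \mu s, \qquad
    B := y + 2\kappa z - \mu a + \mu s.
  \end{equation}
  Then $h(a_j)/\sigma_j = A + \mu\beta_1 p_1$ and $h(b_j)/\sigma_j = B +
  \mu\beta_1 q_1$. Both nodes have weight at most $2\sigma_j$. With $\tau :=
  2\mu\beta \geq \mu\beta + 2\delta$, stability therefore gives
  \begin{equation}\label{eq:signs}
    |A| > \tau \implies a = \operatorname{sign} A, \qquad
    |B| > \tau \implies b = \operatorname{sign} B.
  \end{equation}
  Both $A$ and $B$ are within $4\kappa + \mu$ of $y$. Consequently,
  \begin{equation}\label{eq:follow}
    |y| > 5\kappa \implies a = b = \operatorname{sign} y.
  \end{equation}
  So far we have not used~\eqref{eq:invariant}, so~\eqref{eq:follow} is also
  valid for level $j+1$ if $j < L$.

  As $|z| < 2$, we have $|y| \leq 5\kappa$ by~\eqref{eq:follow}. The second part
  of~\eqref{eq:invariant} now gives $|z| < 1/4$.

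  \begin{claim}\label{cl:interior}
    $|a| < 1$ and $|b| < 1$.
  \end{claim}
  \begin{proof}
    Suppose not. After negating the state if necessary, we have $a = 1$ or $b =
    -1$. In either case $a \geq 3/4$ and $b \leq -3/4$. As $y_{j+1} = a \geq
    3/4$, we get $z' = 2$. This follows from~\eqref{eq:follow} for level $j+1$
    if $j < L$, and from the stability of $t^*$ if $j = L$. Thus
    \[
      A = y + \mu + (2\kappa - \mu)(1 + b) + \mu s.
    \]
    We distinguish two cases according to the value $t$ of the tip of ladder
    $j$.

    Suppose that $t = 1$. Lemma~\ref{lem:ladder} gives $z,s \geq -4\beta$, and
    hence $y \geq -\mu/5$ by~\eqref{eq:invariant}. Therefore $A \geq -\mu/5 +
    \mu - 4\beta\mu > \tau$, and $a = 1$ by~\eqref{eq:signs}. It follows that $z
    \geq 0$, so Lemma~\ref{lem:ladder} gives $s = 2$. But then $B \geq -\mu/5 -
    \mu + 2\mu > \tau$, which forces $b = 1$, a contradiction.

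    Suppose that $t = -1$. Since $-b \geq 3/4$, Lemma~\ref{lem:ladder} applies
    to the negated state. It gives $z,s \leq 4\beta$, and hence $y \leq \mu/5$.
    Therefore
    \[
      B \leq \mu/5 + 8\kappa\beta - 3\mu/4 + 4\beta\mu < -\tau,
    \]
    and $b = -1$. It follows that $z \leq 0$, so Lemma~\ref{lem:ladder} gives $s
    = -2$. But then $A \leq \mu/5 + \mu - 2\mu < -\tau$, which forces $a = -1$,
    again a contradiction.
  \end{proof}

  By the claim and~\eqref{eq:signs} we have $|A|,|B| \leq \tau$. The bound on
  $B$ and~\eqref{eq:invariant} give
  \[
    (\gamma + 2\kappa)|z| \leq \mu/10 + \mu + 2\mu + \tau,
  \]
  so $|z| \leq 7\mu$. From~\eqref{eq:AB} we have $A - B = \kappa z' - (2\kappa -
  2\mu)a - \mu z$, and thus
  \[
    |y_{j+1} - \gamma z_{j+1}| = |a - \gamma z'| \leq
    \frac{7\mu^2 + 2\tau}{2\kappa - 2\mu} \leq \frac{8\mu^2}{\kappa} \leq
    \frac{\mu}{10}.
  \]
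  Finally, $|z'| = 2$ would imply $|a| \geq 2\gamma - \mu/10 > 1$. Hence $|z'| <
  2$, as required.
\end{proof}

\subsection{Adjusting the weights}

A vertex in the clique of a tip must have degree exactly $d$, and it is adjacent
to all vertices in the neighbouring sets. This prescribes the sizes of these
sets. For long ladders we meet the requirement by adjusting one of the ratios
$\beta_i$. Near the end of the spine this is not possible, and we increase the
weights of a bounded number of nodes instead. The additional weight is
distributed in the same proportions as that of a much heavier node whose field
almost vanishes, so it has almost no effect on the fields.

\begin{proposition}\label{prop:network}
  There is a constant $\Lambda > 0$ such that for every $\sigma \geq 10^{42}$
  there is a network with the following properties.
  \begin{enumerate}[leftmargin=3em, label=\textup{(N\arabic*)}]
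    \item\label{N-tips} Every tip $t$ has $r \in \{1,2\}$ neighbours, called its
      {\em anchors}. They are ordinary and are joined to $t$ with equal weights,
      and no node is an anchor of two tips. There is $\xi(t) \in [10^{-20},
      1/50]$ such that $W(t) = \xi(t)(1 - \xi(t))$ and each anchor of $t$ has
      weight $(1 - \xi(t))/r$.
    \item\label{N-simple} All ordinary nodes $u,v$ satisfy $W(v) \geq 1/3$ and
      $w(u,v) \leq W(u)W(v)$.
    \item\label{N-bounded} Every node has $O(1)$ neighbours, and $W(u) =
      O(W(v))$ for all ordinary neighbours $u,v$. There are $O(\log^2\sigma)$
      nodes, and $\sum_v W(v) = \Lambda\sigma + O(\log\sigma)$.
    \item\label{N-top} There are two ordinary nodes $a_0,b_0$, which are not
      anchors, with $w(u,v) \geq \sigma/2$ for all $u,v \in \{a_0,b_0\}$. Each
      $v \in \{a_0,b_0\}$ satisfies $W(v) \leq 1.1\sigma$ and $w(v,a_0) +
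      w(v,b_0) \geq 0.96\, W(v)$.
    \item\label{N-order} The nodes can be ordered, starting with $a_0,b_0$, so
      that every other node $v$ is joined to earlier nodes with total weight at
      least $0.9\, W(v)$.
    \item\label{N-stable} If all nodes are $\eta$-stable in a state $x$, then
      $x(a_0) = x(b_0) \in \{-1,1\}$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Choose $L$ so that $\sigma_L = \kappa^L \sigma \in (\kappa/2, 1/2]$, and put
  \[
    \omega^* := \frac{2 + \beta}{2(2 + 3\beta)^2} \in (1/5, 1/4).
  \]
  We take a comb with the following ladders. Call level $j$ {\em long} if
  $\beta\mu\sigma_j \geq \omega^*$, and {\em short} otherwise. For a short level
  let $k = 2$ and $\beta_1 = \beta_2 = \beta$, so that $\omega_k < \omega^*$.
  For a long level let $k \geq 2$ be maximal with $\beta^{k-1}\mu\sigma_j \geq
  \omega^*$. Set $\beta_i = \beta$ for $i \neq k-1$, and choose $\beta_{k-1} \in
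  (\beta^2,\beta]$ so that $\omega_k = \omega^*$. At most seven levels are
  short, and level $L$ is one of them. In this proof $w,W,h$ refer to the comb,
  and $w',W',h'$ to the final network.

  Every tip $t$ has $10^{-20} \leq W(t) \leq 1/100$. Let $\xi(t)$ be the smaller
  root of $\xi(1 - \xi) = W(t)$, so that $W(t) \leq \xi(t) \leq 2W(t)$. Define
  the {\em target} of an anchor of $t$ to be $(1 - \xi(t))/r$, where $r$ is the
  number of anchors of $t$. The target of any other ordinary node $v$ is
  $\max\{W(v),1\}$. Let $\pi(v)$ be the target of $v$ minus $W(v)$.

  The tip of a ladder has weight $4\beta\omega_k$, and each of its anchors has
  weight $(2 + 3\beta)\omega_k$. If $\omega_k = \omega^*$, then $\xi(t) =
  2\beta/(2 + 3\beta)$ and the anchors have exactly their target weight. If
  $\omega_k < \omega^*$, their weight is smaller and their target is larger. The
  only other anchor is $a_L$, and $W(a_L) < 0.6$ is below its target. Hence $0
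  \leq \pi(v) \leq 1$ for all ordinary $v$. Call $v$ {\em light} if $\pi(v) >
  0$. Light nodes occur only in short levels and their ladders. There are thus
  at most $42$ of them, and each has $W(v) \geq 2\beta\mu\sigma_L \geq
  10^{-13}$.

  Let $\ell \geq 1$ be such that $10^{40} \leq \sigma_\ell < 10^{42}$, and let
  $R$ be the set of neighbours of $b_\ell$. It consists of $a_{\ell-1}$,
  $a_\ell$, $b_\ell$, and the nodes $p_1,q_1$ of ladder $\ell$. Each of them has
  weight at least $10^{36}$, so none is light or an anchor. For every light $v$
  and every $u \in R$ set
  \[
    w'(v,u) = w'(u,v) := w(v,u) + \pi(v) \frac{w(b_\ell,u)}{W(b_\ell)},
  \]
  and leave all other weights unchanged. For every light $v$, the weight $W'(v)
  \leq 1$ equals its target, and in every state
  \begin{equation}\label{eq:light-field}
    h'(v) = h(v) + \pi(v) h(b_\ell)/W(b_\ell).
  \end{equation}
  For $u \in R$, both $W'(u) - W(u)$ and $|h'(u) - h(u)|$ are at most $42 \leq
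  10^{-34} W(u)$. Nothing changes at the other nodes.

  Property~\ref{N-tips} holds by construction. Ordinary nodes other than anchors
  have $W'(v) \geq 1$, and anchors have $W'(v) \geq 0.49$. Since $k \geq 2$ in
  every ladder, no two anchors are neighbours, and no anchor has a loop. As
  $w'(u,v) \leq \min\{W'(u),W'(v)\}$, we obtain~\ref{N-simple}.

  The bounds on the numbers of neighbours and nodes in~\ref{N-bounded} are
  clear. The bound on the ratios holds because all $\beta_i$ are at least
  $\beta^2$ and the nodes of $R$ have weight $O(1)$. Let $\Lambda$ be the sum of
  the node weights in the infinite comb with $\sigma = 1$, that is, with
  infinitely many levels, infinite ladders, and all $\beta_i = \beta$. This is a
  convergent sum of geometric series. Compare our network with the infinite comb
  scaled by $\sigma$. Each of the $O(\log\sigma)$ ladders is altered or
  truncated only where its weights are $O(1)$. The same is true of the spine,
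  and the added weights sum to $O(1)$. This proves~\ref{N-bounded}.

  Property~\ref{N-top} can be read off from the definition of a comb.
  For~\ref{N-order}, list level $0$, then ladder $0$ from its base to its tip,
  then level $1$, and so on, ending with $t^*$. In the comb, each node after
  level $0$ is joined to earlier nodes with weight at least $0.95\,W(v)$. The
  weight added at a light node goes to earlier nodes, and the weight added at $u
  \in R$ is at most $10^{-34}W(u)$.

  It remains to prove~\ref{N-stable}. Let all nodes be $\eta$-stable in the
  final network. Then every node which is not light is $(2 \cdot
  10^{-34})$-stable in the comb, and in particular $\delta$-stable. Suppose for
  a contradiction that $|z_0| < 2$. As $y_0 = \gamma z_0$,
  property~\eqref{eq:invariant} holds for $j = 0$. Levels $0, \dots, \ell+1$ are
  long, so we may apply Lemma~\ref{lem:step} for $j = 0, \dots, \ell$. It shows
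  that~\eqref{eq:invariant} holds for $\ell + 1$ and that $|x(b_\ell)| < 1$. The
  latter implies $|h(b_\ell)| \leq 2 \cdot 10^{-34}\, W(b_\ell)$.

  Now let $v$ be light. If $x(v) < 1$, then by~\eqref{eq:light-field}
  \[
    h(v) \leq \eta W'(v) + 2 \cdot 10^{-34} \leq 10^{-33} \leq \delta W(v),
  \]
  and symmetrically if $x(v) > -1$. So all nodes are $\delta$-stable in the
  comb. We may therefore apply Lemma~\ref{lem:step} for $j = \ell+1, \dots, L$
  as well, and conclude that $|z_{L+1}| < 2$. This contradicts $x(t^*) \in
  \{-1,1\}$.
\end{proof}

\subsection{From the network to a regular graph}

We can now prove the main theorem, which we first restate.

\begin{mainagain}
  There is a constant $C$ such that for all integers $d \geq C$ and $n \geq Cd$
  with $dn$ even, there is a $d$-regular graph on $n$ vertices which has no
  internal partition. Equivalently, this graph is $(1/2)$-resilient with respect
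  to connectivity.
\end{mainagain}
\begin{proof}
  In this proof $o(1)$ denotes a quantity which tends to zero as $C \to \infty$,
  uniformly in $d$, $n$, and the nodes involved. Put $\zeta := \eta/10$, and
  take the network given by Proposition~\ref{prop:network} for $\sigma :=
  n/(\Lambda d)$.

  We split $n$ vertices into sets $V_v$, one for each node. For a tip $t$ with
  $r$ anchors, choose $|V_t| = \xi(t)d + O(1)$ so that $r$ divides $d + 1 -
  |V_t|$, and give each anchor $(d + 1 - |V_t|)/r$ vertices. Give every other
  ordinary node $v \neq a_0$ exactly $\ceil{W(v)d}$ vertices, and put the
  remaining vertices into $V_{a_0}$. By~\ref{N-bounded} we have $|V_{a_0}| =
  W(a_0)d + O(d\log^2\sigma)$. Together with~\ref{N-tips} and~\ref{N-top}, this
  shows that
  \begin{equation}\label{eq:sizes}
    |V_v| = (1 + o(1))W(v)d \quad \text{for every ordinary node } v.
  \end{equation}
  A vertex is called {\em ordinary} if its node is.

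  For every tip $t$, make $V_t$ a clique and join it completely to the sets of
  its anchors. The vertices of $V_t$ now have degree exactly $d$. For distinct
  ordinary neighbours $u,v$, place between $V_u$ and $V_v$ a graph from
  Lemma~\ref{lem:pieces} with $\floor{(1 - \zeta)w(u,v)d^2}$ edges. For each
  loop at $v$, place inside $V_v$ such a graph with $\floor{(1 -
  \zeta)w(v,v)d^2/2}$ edges. We call these graphs {\em pieces}.
  By~\ref{N-simple} and~\eqref{eq:sizes} there are enough available pairs, the
  sets have size at least $d/4$, and the average degrees are at most $d$. So the
  lemma does apply.

  Let $v$ be ordinary. Every vertex of $V_v$ has
  \begin{equation}\label{eq:degrees}
    (1 - \zeta) \frac{w(v,u)}{W(v)}\, d + o(d) \qquad \text{or} \qquad
    \frac{w(v,u)}{W(v)}\, d + o(d)
  \end{equation}
  neighbours in $V_u$, according to whether $u$ is ordinary or a tip. In the
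  second case we used that $w(v,t)/W(v) = \xi(t)$ if $v$ is an anchor of $t$. As
  $v$ has $O(1)$ neighbours and $\xi(t) \leq 1/50$, every ordinary vertex now
  has degree between $d - 2\zeta d$ and $d - \zeta d/2$.

  \begin{claim}\label{cl:complete}
    One can add a set $F$ of new edges between ordinary vertices so that the
    resulting graph $G$ is $d$-regular.
  \end{claim}
  \begin{proof}
    Take a largest $F$ for which all degrees are at most $d$, and suppose that
    some vertex has degree less than $d$. As $dn$ is even, there are either two
    such vertices $u \neq v$, or one vertex $u = v$ of degree at most $d - 2$.
    The vertices of degree less than $d$ are pairwise adjacent by maximality, so
    there are at most $d$ of them. Only $o(n)$ vertices belong to tips. Hence at
    least $n/2$ vertices lie in at least $\zeta d/2$ edges of $F$ each, and $|F|
    \geq \zeta dn/8$. At most $2\zeta d(2d + 2) < |F|$ edges of $F$ meet $N[u]
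    \cup N[v]$. Take an edge $xy \in F$ which does not, and replace it by $ux$
    and $vy$. This enlarges $F$, a contradiction.
  \end{proof}

  Note that every vertex lies in at most $2\zeta d$ edges of $F$. Suppose now
  that $G$ has an internal partition, and label its parts by $\chi \colon V(G)
  \to \{-1,1\}$. Then
  \begin{equation}\label{eq:happy}
    \chi(y) \sum_{z \in N(y)} \chi(z) \geq 0 \quad \text{for every vertex } y.
  \end{equation}
  Let $m(v)$ be the average of $\chi$ on $V_v$. Define a state by $x(v) :=
  \operatorname{sign} m(v)$ if $|m(v)| \geq 1 - \eta/4$, and $x(v) := m(v)$
  otherwise.

  \begin{claim}\label{cl:stable}
    All nodes are $\eta$-stable in the state $x$.
  \end{claim}
  \begin{proof}
    Put $f(v) := \sum_u w(v,u)m(u)/W(v)$. The field of $x$ satisfies $|h(v)/W(v)
    - f(v)| \leq \eta/4$.

    Let $t$ be a tip. All vertices of $V_t$ have the same closed neighbourhood.
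    By~\eqref{eq:happy}, the sum of $\chi$ over this neighbourhood is at least
    $1$ if $V_t$ contains a vertex labelled $1$, and at most $-1$ if it contains
    a vertex labelled $-1$. So $\chi$ is constant on $V_t$, and $x(t) = m(t) \in
    \{-1,1\}$. The anchors of $t$ have sets of equal size and are joined to $t$
    with equal weights, so~\eqref{eq:happy} reads
    \[
      |V_t| - 1 + (d + 1 - |V_t|)\, x(t) f(t) \geq 0.
    \]
    As $\xi(t) \leq 1/50$, this gives $x(t)f(t) \geq -1/40$. Thus $t$ is stable.

    Let $v$ be ordinary with $x(v) < 1$. Then $m(v) < 1 - \eta/4$, so the set
    $S$ of vertices in $V_v$ labelled $-1$ has size at least $\eta|V_v|/8$. For
    each ordinary neighbour $u$ of $v$, apply
    Lemma~\ref{lem:pieces}\ref{piece-disc} to $S$ and each of the two label
    classes in $V_u$. (This property is symmetric in $X$ and $Y$.) The error
    terms are $o(d|V_v|)$, because $|V_u| = O(|V_v|)$ by~\ref{N-bounded}. The
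    edges to a tip form a complete bipartite graph, and the edges of $F$
    contribute at most $2\zeta d|S|$ in absolute value.
    Using~\eqref{eq:degrees} and~\eqref{eq:happy}, we obtain
    \[
      0 \geq \sum_{y \in S} \sum_{z \in N(y)} \chi(z) \geq d|S| \big( f(v) -
      3\zeta \big) - o(d|V_v|).
    \]
    Hence $f(v) \leq 3\zeta + o(1) \leq \eta/2$, and so $h(v) \leq \eta W(v)$.
    The case $x(v) > -1$ is symmetric.
  \end{proof}

  By~\ref{N-stable} we may assume that $x(a_0) = x(b_0) = 1$. Let $S$ now be the
  set of vertices in $V_{a_0} \cup V_{b_0}$ labelled $-1$. It contains at most
  an $\eta$-fraction of each of the two sets. By~\ref{N-top}
  and~\eqref{eq:sizes}, the three pieces inside $V_{a_0} \cup V_{b_0}$ satisfy
  the hypotheses of Lemma~\ref{lem:pieces}\ref{piece-small}. Together they thus
  have at most $3d|S|/20$ edges inside $S$. On the other hand, by~\ref{N-top}
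  and~\eqref{eq:degrees}, these pieces contain all but at most $d/20$ of the
  edges at each vertex of $S$. Each such vertex has at least $d/2$ neighbours
  labelled $-1$, so the pieces have at least $9d|S|/40$ edges inside $S$. It
  follows that $S$ is empty.

  Finally, go through the remaining nodes $v$ in the order given
  by~\ref{N-order}, and suppose that all vertices of earlier nodes are labelled
  $1$. Every vertex of $V_v$ has at least $0.8d$ neighbours among them. This
  follows from~\eqref{eq:degrees} if $v$ is ordinary, and from $|V_v| \leq d/50
  + O(1)$ if $v$ is a tip. By~\eqref{eq:happy}, all of $V_v$ is labelled $1$.
  Therefore one part of the partition is empty, a contradiction.
\end{proof}

It remains to show that no regular graph is more resilient than the ones just
constructed.

\begin{proposition}\label{prop:optimal}
  Every $d$-regular graph $G$ with $d \geq 3$ satisfies $\rho(G) \leq
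  \floor{d/2} + 1$.
\end{proposition}
\begin{proof}
  Apply Theorem~\ref{thm:stiebitz} with $s = t = \floor{(d-1)/2}$, and let $H$
  consist of the edges between the two parts. Then $G - H$ is disconnected, and
  $H$ has maximum degree at most $d - \floor{(d-1)/2} = \floor{d/2} + 1$.
\end{proof}

A $d$-regular graph $G$ is $(1/2)$-resilient with respect to connectivity if and
only if $\rho(G) > \floor{d/2}$. Hence Theorem~\ref{thm:extremal} follows from
Theorem~\ref{thm:main} and Proposition~\ref{prop:optimal}.

\end{document}
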